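\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\is}{\mathrm{is}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Ghat}{\widehat{G}}
\def\dd{\mathrm{d}}

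\begin{document}

\title[Co-amenability in Finite Time]{Co-amenability in Finite Time and
  the Congruence Subgroup Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study finite index subgroups $\Lambda$ of a co-compact irreducible
  lattice $\Gamma$ in a semi-simple group of rank $r \ge 2$. Running the
  co-amenability half of stabilizer rigidity in finite time, we show
  that $\log|\Lambda^{\ab}| = O([\Gamma:\Lambda]^{1/(2r-1)})$ for
  congruence subgroups, and for all $\Lambda$ under property (T). We
  deduce the abelian part of Serre's congruence subgroup conjecture for
  anisotropic groups of large rank. For example, for the norm one group
  of a division algebra of degree at least five that splits at a real or
  finite place of $S$, every solvable cover of an $S$-congruence
  subgroup is a congruence cover.
\end{abstract}

\maketitle
\tableofcontents

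\section{Introduction}

By a {\em semi-simple group} we mean a finite product $G = \prod_i G_i$,
where $G_i$ is the group of points of a simply connected, almost simple,
isotropic algebraic group over a local field of characteristic zero. The
{\em rank} $r$ of $G$ is the sum of the ranks of its factors. A lattice
$\Gamma < G$ is {\em irreducible} if every $G_i$ is ergodic on
$\Gamma\backslash G$.

When $r \ge 2$, few subgroups of $\Gamma$ can serve as stabilizers of a
measure preserving action. Margulis~\cite{margulis} proved that normal
subgroups are central or of finite index, and Stuck and Zimmer~\cite{sz}
extended this to ergodic invariant random subgroups (IRSs) under property
(T). Hartman and Tamuz~\cite{ht} isolated the half of the argument that
does not need (T): they extract almost invariant measures from random
walks on coset spaces, and conclude that stabilizers are co-amenable. A
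spectral gap then turns co-amenability into co-finiteness. Machado and
Yifrach~\cite{my} recently completed this second half for all irreducible
lattices in real groups of higher rank.

What remains of the classification is to say which subgroups of finite
index there are. The arguments above are asymptotic, and give no bound on
the index. The expected answer is Serre's congruence subgroup
conjecture~\cite{serre}, which we now recall.

Let $\bG$ be an absolutely almost simple, simply connected group over a
number field $k$, and write $G_v = \bG(k_v)$. Let $S$ be a finite set of
places that contains the infinite ones, and such that $\bG$ is isotropic
at each finite place in $S$. Let $G$ be the product of the non-compact
groups $G_v$, $v \in S$, and assume that its rank $r$ is at least two.
Let $\Gbar$ be the restricted product of the $G_v$ over $v \notin S$. The
{\em congruence subgroups} are the groups $\Gamma_H = \bG(k) \cap H$,
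with $H \le \Gbar$ compact and open. They are irreducible lattices in
$G$, and they are co-compact if $\bG$ is anisotropic over $k$. Completing
$\bG(k)$ with respect to all of their finite index subgroups gives a
locally compact group $\Ghat$, and an exact sequence
\begin{align*}
  1 \longrightarrow C \longrightarrow \Ghat \longrightarrow \Gbar
  \longrightarrow 1 .
\end{align*}
The profinite group $C$ is the {\em congruence kernel}, and Serre's
conjecture is that it is finite. This is known for isotropic $\bG$ and
for most anisotropic groups outside of type $A$; see~\cite{pr-survey}. The
basic open case is $\bG = \SL_{1,D}$, the norm one group of a division
algebra $D$.

In this paper we make both halves of stabilizer rigidity quantitative for
commutator subgroups. The resulting bound is strong enough to control the
abelian quotients of $C$. We write $\Lambda^{\ab} =
\Lambda/[\Lambda,\Lambda]$; for the lattices that we consider this is a
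finite group~\cite{margulis}.

\begin{maintheorem}
  \label{thm:homology}
  Let $\Gamma$ be a co-compact irreducible lattice in a semi-simple group
  $G$ of rank $r \ge 2$. Assume that either
  \begin{enumerate}
  \item[(a)] every $G_i$ has property (T), and $\cL$ is the family of all
    finite index subgroups of $\Gamma$; or
  \item[(b)] $\Gamma$ is a congruence subgroup, and $\cL$ is the family
    of congruence subgroups contained in it.
  \end{enumerate}
  Then there is a constant $\kappa$ such that for every $\Lambda \in \cL$
  \begin{align*}
    \log|\Lambda^{\ab}| \le \kappa\,[\Gamma:\Lambda]^{\frac{1}{2r-1}}.
  \end{align*}
\end{maintheorem}

The second theorem involves three standard notions. The {\em Coxeter
  number} $h$ of $\bG$ is defined by $\dim\bG = l(h+1)$, where $l$ is the
absolute rank; for a division algebra of degree $n$ it equals $n$. The
{\em metaplectic kernel} $M(S,\bG)$ is the group of topological central
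extensions of $\Gbar$ by $\R/\Z$ that split over $\bG(k)$. It is
finite~\cite{pr-meta}. Finally, let $G_{\an}$ be the product of the
compact groups $G_v$ over the finitely many finite places at which $\bG$
is anisotropic. The {\em Margulis-Platonov property} says that every
non-central normal subgroup of $\bG(k)$ is the preimage of an open normal
subgroup of $G_{\an}$. It is the usual standing hypothesis in this
subject, and is a theorem for all groups
$\SL_{1,D}$~\cite{segev,segev-seitz}.

\begin{maintheorem}
  \label{thm:csp}
  Let $\bG$ be anisotropic over $k$ and have the Margulis-Platonov
  property. If $r > h/2+1$, then $C^{\ab} = C/\overline{[C,C]}$ is
  finite, and is central in $\Ghat/\overline{[C,C]}$. Its dual embeds in
  $M(S,\bG)$.
\end{maintheorem}

This does not prove Serre's conjecture in full, since we do not exclude
non-abelian simple quotients of $C$. Nor does it reach the groups with
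$r \le h/2+1$, such as lattices in $\SL_3(\R)$ and $\SL_4(\R)$, or
quaternion algebras with $r=2$. It does apply to the groups
$\SL_{1,D}$ that give lattices in $\SL_n(\R)$ and $\SL_n(\Q_p)$ for
$n \ge 5$, and to all quaternion algebras with $r \ge 3$.

Both theorems rest on the following finitary form of co-amenability. It
provides almost invariant measures, as in~\cite{ht}, together with a bound
on how far they spread. Here and below $\|\cdot\|$ is the total variation
norm when applied to measures.

\begin{maintheorem}
  \label{thm:finite-time}
  In the setting of Theorem~\ref{thm:homology}, let $\Lambda_n \in \cL$,
  and let $R_n$ satisfy $R_n/[\Gamma:\Lambda_n]^{1/(2r-1)} \to \infty$.
  Then there are absolutely continuous probability measures $\zeta_n$ on
  $[\Lambda_n,\Lambda_n]\backslash G$ such that
  \begin{enumerate}
  \item $\|\zeta_n g - \zeta_n\| \to 0$, uniformly for $g$ in compact
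    subsets of $G$;
  \item for large $n$, $\zeta_n$ is carried by a set that has at most
    $e^{R_n}$ points above each point of $\Lambda_n\backslash G$.
  \end{enumerate}
\end{maintheorem}

The exponent has a simple explanation. A random orbit segment of the
diagonal group, of side length $T$, is a box with $T^r$ points, and a face
of such a box has $T^{r-1}$ points. So a face of one random box comes near
a second random box as soon as $T^{2r-1}$ exceeds the volume. At the
meeting point the two orbits can exchange their futures. This does not
change the sum of their homology classes, and it moves the starting point
of the first box along a root group. Hence the sum of the classes forgets
the starting point.

\subsection{Applications}

Theorem~\ref{thm:homology} bounds both the torsion in first homology and
the first Betti number over every finite field.

\begin{corollary}
  \label{cor:manifolds}
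  Let $N$ be a closed manifold that is locally isometric to an
  irreducible symmetric space of non-compact type and rank $r \ge 2$.
  There is a $\kappa$ such that every connected $d$-sheeted cover $N'$ of
  $N$ satisfies $\log|H_1(N';\Z)| \le \kappa\, d^{1/(2r-1)}$.
\end{corollary}

Above the threshold of Theorem~\ref{thm:csp}, the first homology of a
congruence subgroup is determined by congruences, up to a bounded factor.

\begin{corollary}
  \label{cor:eisenstein}
  In the setting of Theorem~\ref{thm:csp}, for every compact open
  $H \le \Gbar$ the natural map $\Gamma_H^{\ab} \to H/\overline{[H,H]}$
  is onto, and its kernel has order at most $|M(S,\bG)|$.
\end{corollary}

For division algebras we obtain the congruence subgroup property for
solvable covers.

\begin{corollary}
  \label{cor:solvable}
  Let $D$ be a central division algebra of degree $n$ over $k$, and let
  $\bG = \SL_{1,D}$. Assume that $D$ splits at some real or finite place
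  in $S$, and that $r > n/2+1$; the latter is automatic if $n \ge 5$.
  Then $C = \overline{[C,C]}$. Consequently, the kernel of any
  homomorphism from a congruence subgroup to a finite solvable group is
  again a congruence subgroup.
\end{corollary}

\subsection{Related work}

The trivial bound on $\log|\Lambda^{\ab}|$ is linear in the index.
Sublinear bounds were proved for right-angled lattices by Ab\'ert,
Gelander and Nikolov~\cite{agn}, and for many non-uniform lattices by
Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau~\cite{abfg}. For general
higher rank lattices, Fr\k{a}czyk~\cite{fraczyk} proved sublinear growth of
first homology mod $2$, and Fr\k{a}czyk, Mellick and Wilkens~\cite{fmw}
proved it for the number of generators. Slutsky~\cite{slutsky} recently
proved it for torsion, with quantitative refinements. The last three
results are not confined to one commensurability class, while ours is. We
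know of no earlier power saving for general co-compact lattices. A
different effective approach to the Stuck-Zimmer theorem, aimed at the
injectivity radius, is due to Gekhtman, Machado, Solan and
Yifrach~\cite{gmsy}.

That an infinite congruence kernel forces fast growth in congruence
subgroups goes back to Lubotzky~\cite{lubotzky}. Playing an upper bound
on multiplicities against the minimal degree of a finite group of Lie type
is the method of Sarnak and Xue~\cite{sx}. Orbits that reconnect at a near
crossing appear in quantum chaos, in the work of Sieber and
Richter~\cite{sr}. Proposition~\ref{prop:gap} uses the spectral gap
argument for commuting groups that is familiar from Popa~\cite{popa}.

\section{Mixing and the homology cocycle}
\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:gap} we fix a semi-simple group $G$
of rank $r \ge 2$ and a co-compact irreducible lattice $\Gamma < G$.
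Implied constants never depend on the subgroup $\Lambda \le \Gamma$.

\subsection{Roots}

Choose a maximal split torus and a system of positive roots in each
factor, and let $\alpha_1,\ldots,\alpha_r$ be the simple roots of all the
factors together. Let $U$ and $U^-$ be the unipotent groups of the
positive and of the negative roots, and let $U_j \le U$ be the root group
of $\alpha_j$. Let $P$ be the minimal parabolic subgroup that contains
$U^-$. In the torus to which $\alpha_j$ belongs, pick $a_j$ with
$|\alpha_j(a_j)| < 1$ and $\alpha_i(a_j) = 1$ for $i \ne j$. For
$t \in \Z^r$ write $a^t = a_1^{t_1}\cdots a_r^{t_r}$ and
$|t| = \max_j|t_j|$. We write $t \ge 0$ if all $t_j \ge 0$.

The following is standard; see~\cite[Chapter I]{margulis}.

\begin{fact}
  \label{fact:roots}
  \begin{enumerate}
  \item $UP$ is open in $G$, and multiplication $U \times P \to UP$ is an
    analytic isomorphism.
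  \item If $u \in U$ and $b \in P$ tend to $e$, then so do $a^t u a^{-t}$
    and $a^{-t} b a^t$, uniformly in $t \ge 0$.
  \item As $\min_j t_j \to \infty$, $a^t u a^{-t} \to e$ and
    $a^{-t} u^- a^t \to e$, uniformly for $u$ and $u^-$ in compact subsets
    of $U$ and $U^-$.
  \item $U_j$ commutes with $a^t$ whenever $t_j = 0$.
  \item $G$ is generated by $U^-$ and $U_1,\ldots,U_r$, and each $G_i$ has
    no proper non-central normal subgroup.
  \end{enumerate}
\end{fact}

\subsection{Uniform mixing}

For $\Lambda \le \Gamma$ of finite index, let $X = \Lambda\backslash G$,
with its invariant probability measure $m$. Let $\rho$ be the
representation of $G$ on $L^2_0(X)$, the functions of mean zero. Fix good
maximal compact subgroups $K_i \le G_i$, and let $K = \prod_i K_i$. If $F$
is a finite set of irreducible representations of $K_i$ or of $K$, let
$e_F$ be the projection onto the corresponding isotypic subspace.

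\begin{definition}
  A family $\cL$ of finite index subgroups of $\Gamma$ is {\em uniformly
    mixing} if there is a $\delta > 0$ such that, for each $i$ and each
  finite set $F$ of irreducible representations of $K_i$,
  \begin{align*}
    \|e_F\,\rho(g)\,e_F\| = O_F\big(\|\mathrm{Ad}\,g\|^{-\delta}\big)
    \qquad\text{for all } g \in G_i,\ \Lambda \in \cL.
  \end{align*}
\end{definition}

\begin{fact}
  \label{fact:mixing}
  Both families in Theorem~\ref{thm:homology} are uniformly mixing.
\end{fact}

In case (a), $\rho$ has no $G_i$-invariant vectors, and this is the
uniform decay of matrix coefficients of Kazhdan
groups~\cite{cowling,chh,oh}. In case (b), strong approximation embeds
$\rho$ in $L^2_0(\bG(k)\backslash\bG(\mathbb{A}))$, and the decay follows
from Clozel's property $(\tau)$~\cite{clozel}; see~\cite{gmo}.

Since the factors commute, uniform mixing gives a $\delta' > 0$ such that
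for every finite set $F$ of irreducible representations of $K$
\begin{align}
  \label{eq:decay}
  \|e_F\,\rho(a^t)\,e_F\| = O_F\big(e^{-\delta'|t|}\big),
  \qquad t \in \Z^r.
\end{align}

\subsection{The homology cocycle}

Fix a relatively compact Borel set $\cF$ with
$G = \bigsqcup_{\gamma \in \Gamma}\gamma\cF$, and a compact identity
neighborhood $B \subset G$. Given $\Lambda$, let $V = [\Gamma:\Lambda]$
and $A = \Lambda^{\ab}$, written additively. Choose representatives
$\gamma_1,\ldots,\gamma_V$ for $\Lambda\backslash\Gamma$, so that each
$x \in X$ has a unique lift $\tilde x \in \bigsqcup_i\gamma_i\cF$. For
$g \in G$ we have $\tilde x g = \lambda\,\widetilde{xg}$ for a unique
$\lambda \in \Lambda$. Let $c(x,g)$ be the class of $\lambda$ in $A$. Then
\begin{align*}
  c(x,gg') = c(x,g) + c(xg,g').
\end{align*}
We identify $[\Lambda,\Lambda]\backslash G$ with $Y = X \times A$, on which
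$G$ acts by $(x,z)g = (xg,\,z - c(x,g))$. We give $Y$ the product of $m$
and the counting measure.

\begin{lemma}
  \label{lem:cocycle}
  \begin{enumerate}
  \item There is a function $\varepsilon \colon G \to [0,1]$, independent
    of $\Lambda$, such that $\varepsilon(g) \to 0$ as $g \to e$, and
    $m\{x : c(x,g) \ne 0\} \le \varepsilon(g)$.
  \item For $R \ge 1$, the set
    $\{c(x,\beta a^t) : x \in X,\ \beta \in B,\ |t| \le R\}$ has at most
    $Ve^{O(R)}$ elements.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\tilde x \in \gamma_i\cF$. Then $\tilde x g \in \gamma_i\gamma\cF$
  for some $\gamma \in \Gamma \cap \cF g\cF^{-1}$. The value $c(x,g)$
  depends only on $i$ and $\gamma$, and is zero if $\gamma = e$. So (1)
  holds with
  $\varepsilon(g) = \mathrm{vol}(\cF g\setminus\cF)/\mathrm{vol}(\cF)$. In
  (2) there are $V$ choices for $i$. There are $e^{O(R)}$ choices for
  $\gamma$, since $\Gamma$ is discrete and the compactly generated group
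  $G$ has at most exponential volume growth.
\end{proof}

\section{Random orbit segments and almost invariant measures}
\label{sec:exchange}

This section proves Theorem~\ref{thm:finite-time}, for any uniformly
mixing family $\cL$. Let $\Lambda_n$ and $R_n$ be as in its statement, and
let $V_n = [\Gamma:\Lambda_n]$. Choose positive integers $T_n$ and $M_n$
with
\begin{align}
  \label{eq:scales}
  T_n^{2r-1}/V_n \to \infty, \qquad M_n/T_n \to \infty, \qquad
  M_n/R_n \to 0 .
\end{align}
From now on we omit the index $n$, and $o(1)$ refers to $n \to \infty$.
Measures on $G$, and elements of $G$ that are called fixed, do not depend
on $n$.

\subsection{The measures}

Let $\psi$ be a probability measure on $G$. A {\em configuration} is a
tuple $\omega = (x,\beta,x_2,\tau_1,\tau_2)$ in
$X \times G \times X \times \Z^r \times \Z^r$. Under the measure
$\mathbb{P}_\psi$ its five entries are independent, $x$ and $x_2$ have law
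$m$, $\beta$ has law $\psi$, and $\tau_1,\tau_2$ are uniform on the
integer points of $[M,2M)^r$. A configuration describes two orbit
segments, starting at $x\beta$ and at $x_2$. The sum of their classes is
\begin{align*}
  W(\omega) = c(x,\beta a^{\tau_1}) + c(x_2,a^{\tau_2}) \in A .
\end{align*}
Let $\zeta_\psi$ be the law of $(x,W(\omega))$ under $\mathbb{P}_\psi$. It
is an absolutely continuous probability measure on $Y$. The map
$\psi \mapsto \zeta_\psi$ is affine, and by the cocycle identity it is
equivariant:
\begin{align}
  \label{eq:zeta}
  \|\zeta_\psi - \zeta_{\psi'}\| \le \|\psi - \psi'\|, \qquad
  \zeta_\psi\,g^{-1} = \zeta_{\delta_g * \psi}.
\end{align}
Write $\psi \sim \psi'$ if $\|\zeta_\psi - \zeta_{\psi'}\| = o(1)$. Our
goal is to show that any two absolutely continuous probability measures on
$G$ are equivalent in this sense.

\subsection{A face meets a box}

Fix $j \in \{1,\ldots,r\}$. Let $\Delta_j$ be the set of integer points
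$t \in [0,T)^r$ with $t_j = 0$, and let $\Delta$ be the set of integer
points of $[T,2T)^r$. Thus $|\Delta_j|\cdot|\Delta| = T^{2r-1}$. The next
lemma says that two starting points look independent even when their
orbits have been forced to meet.

\begin{lemma}
  \label{lem:meet}
  Let $\phi$ be an absolutely continuous probability measure on $G$. Let
  $x,g,t,s$ be independent, where $x$ has law $m$, $g$ has law $\phi$, and
  $t$ and $s$ are uniform on $\Delta_j$ and $\Delta$. Then the law of
  $(x,\,xa^t g a^{-s})$ is within $o(1)$ of $m \times m$ in total
  variation.
\end{lemma}
\begin{proof}
  For $\phi \in L^1(G)$ define a function on $X \times X$ by
  \begin{align*}
    k_\phi(\Lambda g_1,\Lambda g_2) = \mathrm{vol}(X)
    \sum_{\lambda \in \Lambda}\phi(g_1^{-1}\lambda g_2).
  \end{align*}
  Then $\|k_\phi\|_1 \le \|\phi\|_1$, and the integral of $k_\phi$ in either
  variable is $\int\phi$. When $\phi$ is a probability density, $k_\phi$ is
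  the density of $(x,xg)$. So the density of the pair in the statement is
  \begin{align*}
    D_\phi(x,x') = \frac{1}{T^{2r-1}}\sum_{t \in \Delta_j}\sum_{s \in \Delta}
    k_\phi(xa^t,x'a^s).
  \end{align*}
  The map $\phi \mapsto D_\phi$ is a contraction in $L^1$. By the Peter-Weyl
  theorem, it therefore suffices to prove $\|D_\phi - 1\|_2 = o(1)$ for
  $\phi$ that is bounded, compactly supported, left and right $K$-finite,
  and of integral one.

  For such $\phi$ the sum that defines $k_\phi$ has $O(1)$ non-zero terms,
  because $\Gamma$ is discrete and co-compact. Hence
  $\|k_\phi\|_\infty = O(V)$, and so $\|k_\phi\|_2^2 = O(V)$. The function
  $k^0 = k_\phi - 1$ lies in $L^2_0(X) \otimes L^2_0(X)$, and is fixed by
  $e_F \otimes e_F$ for a finite set $F$ that depends only on $\phi$. By
  \eqref{eq:decay},
  \begin{align*}
    \big|\langle(\rho(a^t) \otimes \rho(a^s))k^0,k^0\rangle\big|
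    = O\big(Ve^{-\delta'(|t|+|s|)}\big), \qquad t,s \in \Z^r.
  \end{align*}
  This is summable over $\Z^r \times \Z^r$. Expanding the square gives
  $\|D_\phi - 1\|_2^2 = O(V/T^{2r-1})$, which is $o(1)$ by
  \eqref{eq:scales}.
\end{proof}

\subsection{Exchanging futures}

\begin{proposition}
  \label{prop:exchange}
  Let $\psi$ be an absolutely continuous probability measure on $G$, and
  fix $u \in U_j$. Then $\psi \sim \psi * \delta_u$.
\end{proposition}
\begin{proof}
  Let $\eta > 0$. Choose an identity neighborhood $\mathcal{O} \subset G$
  such that every $g \in \mathcal{O}$ satisfies $\varepsilon(g) \le \eta$
  and $\|\psi * \delta_{ug} - \psi * \delta_u\| \le \eta$.

  Let $\Omega$ be the open set of those $g$ for which both $g$ and $g^{-1}$
  are in $UP$. For $g \in \Omega$ write
  \begin{align*}
    g = u_1b_1, \qquad g^{-1} = u_2b_2, \qquad g^* = b_1u_2,
  \end{align*}
  with $u_1,u_2 \in U$ and $b_1,b_2 \in P$. Since $u_1b_1u_2b_2 = e$, we have
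  $g^* = u_1^{-1}b_2^{-1}$ and $(g^*)^{-1} = u_2^{-1}b_1^{-1}$. It follows
  that $g^* \in \Omega$ and $g^{**} = b_2^{-1}u_2^{-1} = g$. So
  $g \mapsto g^*$ is an analytic involution of $\Omega$, and in particular
  it preserves the Haar measure class.

  At $g = u$ we have $u_1 = u$ and $b_1 = b_2 = e$. By
  Fact~\ref{fact:roots}, $u$ has a compact neighborhood $Q \subset \Omega$
  such that for all $g \in Q$ and $t \ge 0$
  \begin{align}
    \label{eq:small}
    a^t(u^{-1}u_1)a^{-t},\quad a^{-t}b_1a^t,\quad a^{-t}b_2a^t
    \ \in\ \mathcal{O}.
  \end{align}

  We now construct two configurations on one probability space. Let
  $x,\beta,g,t,s,\tau_1,\tau_2$ be independent. Here $x,\beta,\tau_1,\tau_2$
  are distributed as under $\mathbb{P}_\psi$, $g$ is Haar-uniform in $Q$,
  and $t,s$ are uniform on $\Delta_j,\Delta$. Set
  \begin{align*}
    x_1 = x\beta, \qquad y = x_1a^t, \qquad y' = yg, \qquad x_2 = y'a^{-s},
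  \end{align*}
  and let $\omega = (x,\beta,x_2,\tau_1,\tau_2)$. Its two segments pass
  through the nearby points $y$ and $y'$. The exchanged configuration is
  $\hat\omega = (x,\hat\beta,\hat x_2,\hat\tau_1,\hat\tau_2)$, where
  \begin{align*}
    \hat\beta &= \beta\,a^tu_1a^{-t}, & \hat\tau_1 &= t + (\tau_2 - s), \\
    \hat x_2 &= x_2\,a^su_2a^{-s}, & \hat\tau_2 &= s + (\tau_1 - t).
  \end{align*}
  Its first segment starts at $\hat x_1 = x\hat\beta = yu_1a^{-t}$. Note that
  \begin{align}
    \label{eq:hat-pair}
    x_2 = x_1a^tga^{-s} \qquad\text{and}\qquad
    \hat x_2 = \hat x_1a^tg^*a^{-s}.
  \end{align}

  {\em The law of $\omega$.} The point $x_1$ has law $m$ and is independent
  of $(\beta,g,t,s,\tau_1,\tau_2)$. So $(x_1,x_2)$ is independent of
  $(\beta,\tau_1,\tau_2)$, and by \eqref{eq:hat-pair} and
  Lemma~\ref{lem:meet} its law is within $o(1)$ of $m \times m$. Since
  $x = x_1\beta^{-1}$, the law of $\omega$ is within $o(1)$ of
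  $\mathbb{P}_\psi$.

  {\em The law of $\hat\omega$.} Likewise, $\hat x_1$ has law $m$ and is
  independent of $(\beta,g,t,s,\tau_1,\tau_2)$. The law of $g^*$ is absolutely
  continuous, so by Lemma~\ref{lem:meet} the law of $(\hat x_1,\hat x_2)$ is
  within $o(1)$ of $m \times m$. Condition on $(\hat x_1,g,t,s)$, which
  determines $\hat x_2$. Then $\hat\beta$ and $(\hat\tau_1,\hat\tau_2)$ are
  independent. As $t_j = 0$, the element $a^t$ commutes with $u$, and so
  $a^tu_1a^{-t} \in u\mathcal{O}$ by \eqref{eq:small}. Hence the conditional
  law of $\hat\beta$ is within $\eta$ of $\psi * \delta_u$. The pair
  $(\hat\tau_1,\hat\tau_2)$ is uniform on a translate of $[M,2M)^{2r}$ by a
  vector with entries of size at most $2T = o(M)$. Altogether, the law of
  $\hat\omega$ is within $\eta + o(1)$ of $\mathbb{P}_{\psi * \delta_u}$.

  {\em The classes agree.} Put
  \begin{align*}
    g_1 = a^{s-\tau_2}b_1a^{\tau_2-s}, \qquad
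    g_2 = a^{t-\tau_1}b_2a^{\tau_1-t}, \qquad g_3 = a^su_2a^{-s}.
  \end{align*}
  For large $n$ all three lie in $\mathcal{O}$: the first two by
  \eqref{eq:small}, since $M \ge 2T$, and the third by
  Fact~\ref{fact:roots}(3). In $G$ we have the identities
  \begin{align*}
    \hat\beta\,a^{\hat\tau_1}g_1 = \beta a^t\,g\,a^{\tau_2-s}, \qquad
    g_3\,a^{\hat\tau_2}g_2 = a^s\,g^{-1}\,a^{\tau_1-t}.
  \end{align*}
  Apply $c(x,\cdot)$ to the first and $c(x_2,\cdot)$ to the second. This
  gives
  \begin{align*}
    c(x,\hat\beta a^{\hat\tau_1}) + z_1
    &= c(x,\beta a^t) + c(y,g) + c(y',a^{\tau_2-s}), \\
    z_3 + c(\hat x_2,a^{\hat\tau_2}) + z_2
    &= c(x_2,a^s) + c(y',g^{-1}) + c(y,a^{\tau_1-t}),
  \end{align*}
  where $z_1 = c(\hat x_1a^{\hat\tau_1},g_1)$,
  $z_2 = c(\hat x_2a^{\hat\tau_2},g_2)$ and $z_3 = c(x_2,g_3)$. Add the two
  lines. The terms $c(y,g)$ and $c(y',g^{-1})$ cancel, and because $A$ is
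  abelian the remaining terms can be regrouped to give
  \begin{align*}
    W(\hat\omega) + z_1 + z_2 + z_3 = W(\omega).
  \end{align*}
  Conditioned on all the variables other than $x$, each $z_i$ is the value of
  $c(\cdot,g_i)$ at a point with law $m$. By Lemma~\ref{lem:cocycle}(1),
  $W(\hat\omega) = W(\omega)$ with probability at least $1 - 3\eta$.

  The two configurations have the same first entry $x$. Therefore
  $\|\zeta_\psi - \zeta_{\psi * \delta_u}\| \le 7\eta + o(1)$, and $\eta$ was
  arbitrary.
\end{proof}

\begin{corollary}
  \label{cor:forget}
  Any two absolutely continuous probability measures $\psi,\psi'$ on $G$
  satisfy $\psi \sim \psi'$.
\end{corollary}
\begin{proof}
  The elements $g \in G$ such that $\psi \sim \psi * \delta_g$ for all
  absolutely continuous $\psi$ form a subgroup. By
  Proposition~\ref{prop:exchange} it contains each $U_j$. It also contains
  $U^-$. Indeed, for fixed $g \in U^-$
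  \begin{align*}
    c(x,\beta g a^{\tau_1}) = c(x,\beta a^{\tau_1})
    + c(x\beta a^{\tau_1},\,a^{-\tau_1}ga^{\tau_1}),
  \end{align*}
  and the last term vanishes with probability $1 - o(1)$, by
  Fact~\ref{fact:roots}(3) and Lemma~\ref{lem:cocycle}(1). So the subgroup
  is all of $G$.

  Integrating over $g$ and using dominated convergence, we get
  $\psi_0 \sim \psi_0 * \psi$ for all absolutely continuous $\psi_0$ and
  $\psi$. Hence $\psi_0 * \psi \sim \psi_0 * \psi'$. Now let $\psi_0$ run
  through an approximate identity. Then $\psi_0 * \psi \to \psi$ and
  $\psi_0 * \psi' \to \psi'$ in norm, and \eqref{eq:zeta} gives
  $\psi \sim \psi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite-time}]
  Let $\psi$ be the normalized Haar measure on $B$, and take
  $\zeta_n = \zeta_\psi$. By \eqref{eq:zeta} and Corollary~\ref{cor:forget},
  $\|\zeta_ng - \zeta_n\| \to 0$ for each $g \in G$. By \eqref{eq:zeta} these
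  functions of $g$ are equicontinuous, so the convergence is uniform on
  compact sets. By Lemma~\ref{lem:cocycle}(2), $W$ takes at most
  $V^2e^{O(M)}$ values, and by \eqref{eq:scales} this is at most $e^{R_n}$
  for large $n$.
\end{proof}

\section{Spectral gap for abelian covers}
\label{sec:gap}

We turn to the second half of the argument. An abelian cover of a
congruence quotient is not known in advance to be a congruence cover, so
Fact~\ref{fact:mixing} does not apply to it. We show that it inherits a
spectral gap nevertheless.

For a character $\chi$ of $\Lambda$, let $L^2(\chi)$ be the space of
functions $f$ on $G$ with $f(\lambda g) = \chi(\lambda)f(g)$ and
$|f| \in L^2(X)$. Then $L^2(Y)$ is the orthogonal sum of the
$G$-representations $L^2(\chi)$. Given a probability measure $\mu$ on $G$,
write
\begin{align*}
  \cE(f) = \int_G\|gf - f\|_2^2\,\dd\mu(g).
\end{align*}
Note that $\cE^{1/2}$ is a seminorm, bounded by $2\|\cdot\|_2$.

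\begin{proposition}
  \label{prop:gap}
  Let $\cL$ be uniformly mixing. There are a compactly supported $\mu$ and
  a $\kappa_0 > 0$ such that $\cE(f) \ge \kappa_0\|f\|_2^2$ for all
  $\Lambda \in \cL$, all $\chi \ne 1$ and all $f \in L^2(\chi)$.
\end{proposition}
\begin{proof}
  A $G$-invariant function is constant, so $L^2(\chi)$ has no non-zero
  invariant vectors. If $G$ has only one factor then it has property (T),
  and the claim follows~\cite[Chapter 6]{bhv}. Assume then that $G$ has
  factors $G_1 \ne G_2$.

  Let $\mu$ be the $K_1$-bi-invariant probability measure on $K_1gK_1$, with
  $g \in G_1$ so large that $\|\rho(\mu)\| \le 1/2$ for all
  $\Lambda \in \cL$. Then
  \begin{align}
    \label{eq:poincare}
    \Big\|\varphi - \int\varphi\,\dd m\Big\|_2^2 \le \cE(\varphi)
    \qquad\text{for all } \varphi \in L^2(X).
  \end{align}
  Suppose that $f \in L^2(\chi)$ is a unit vector with $\cE(f) = \eta^2$ and
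  $\eta < 1/10$. We will show that $\chi = 1$.

  Applying \eqref{eq:poincare} to $|f|$ gives $\||f| - 1\|_2 \le 2\eta$. Write
  $f = |f|f_1$ with $f_1 \in L^2(\chi)$ of modulus one. Then
  $\|f - f_1\|_2 \le 2\eta$, and so $\cE(f_1)^{1/2} \le 5\eta$. Let
  $g \in G_2$ be arbitrary. The function $\varphi = (gf_1)\overline{f_1}$ is
  defined on $X$ and has modulus one. Since $g$ commutes with the support of
  $\mu$, we have $\cE(\varphi)^{1/2} \le 10\eta$. By \eqref{eq:poincare},
  \begin{align*}
    |\langle gf_1,f_1\rangle|^2 = \Big|\int\varphi\,\dd m\Big|^2
    \ge 1 - 100\eta^2 > 0 \qquad\text{for all } g \in G_2.
  \end{align*}
  By the Howe-Moore theorem~\cite{hm}, $L^2(\chi)$ contains a $G_2$-invariant
  vector $f_2 \ne 0$. As $G_2$ is ergodic on $X$, the function $|f_2|$ is
  constant, and every other $G_2$-invariant vector is a scalar multiple of
  $f_2$. So $G$ preserves the line through $f_2$. Since $G$ is perfect it
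  fixes $f_2$, and hence $\chi = 1$.
\end{proof}

\begin{theorem}
  \label{thm:cofinite}
  If $\cL$ is uniformly mixing, then
  $\log|\Lambda^{\ab}| = O([\Gamma:\Lambda]^{1/(2r-1)})$ for
  $\Lambda \in \cL$.
\end{theorem}
\begin{proof}
  Otherwise there are $\Lambda_n \in \cL$ for which
  $R_n = \frac12\log|\Lambda_n^{\ab}|$ satisfies the hypothesis of
  Theorem~\ref{thm:finite-time}. Let $f_n \in L^2(Y_n)$ be the square root of
  the density of $\zeta_n$. It is a unit vector, and $\cE(f_n) \to 0$, because
  $|\sqrt{\xi} - \sqrt{\xi'}|^2 \le |\xi - \xi'|$ for $\xi,\xi' \ge 0$. The
  component of $f_n$ that belongs to the trivial character is its average
  over the fibers of $Y_n \to X_n$. By Cauchy-Schwarz its squared norm is at
  most $e^{R_n}/|\Lambda_n^{\ab}| = e^{-R_n}$. Proposition~\ref{prop:gap} then
  gives $\cE(f_n) \ge \kappa_0(1 - e^{-R_n})$, a contradiction.
\end{proof}

\section{The action on the congruence kernel}
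\label{sec:kernel}

We return to the arithmetic notation of the introduction, with $\bG$
anisotropic over $k$. The general facts on algebraic groups that we use
can be found in~\cite{plr}. Let $\Pi$ be the Pontryagin dual of $C^{\ab}$.
Conjugation in $\Ghat$ induces an action of $\Gbar$ on $\Pi$, and every
element of $\Pi$ has an open stabilizer. Fix a prime $p$, and let
$\pi \le \Pi$ be the $\F_p$-vector space of elements killed by $p$.

\subsection{An upper bound on fixed vectors}

For a totally disconnected locally compact group $H$, let $b^1(H)$ be the
dimension of the space of continuous homomorphisms $H \to \F_p$. Let
$b^2(H)$ be the dimension of the space of topological central extensions
of $H$ by $\F_p$. We extend the notation $\Gamma_H = \bG(k) \cap H$ to all
open subgroups $H \le \Gbar$.

\begin{lemma}
  \label{lem:fixed}
  For every open $H \le \Gbar$,
  $\dim\pi^H \le \log_p|\Gamma_H^{\ab}| + b^2(H)$.
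\end{lemma}
\begin{proof}
  Let $\widehat H \le \Ghat$ be the preimage of $H$. Pushing out
  $\widehat H \to H$ along $\varphi \in \pi^H$ gives a central extension of
  $H$ by $\F_p$, whose class depends linearly on $\varphi$. If the class is
  trivial, then $\varphi$ extends to a continuous homomorphism
  $\widehat H \to \F_p$. Such a homomorphism is determined by its restriction
  to the dense subgroup $\Gamma_H$.
\end{proof}

The term $b^2(H)$ will stay bounded, thanks to the following known results.

\begin{fact}
  \label{fact:b2}
  \begin{enumerate}
  \item $b^2(H_1 \times H_2) = b^2(H_1) + b^2(H_2) + b^1(H_1)b^1(H_2)$, and
    $b^1$ is additive.
  \item Both numbers vanish for a pro-$\ell$ group with $\ell \ne p$. They are
    finite for a compact $\ell$-adic analytic group, for any $\ell$. For a
    uniform pro-$p$ group they are bounded in terms of its
    dimension~\cite{lazard,ddms}.
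  \item If $\bG$ splits at a finite place $w$, then $b^1(G_w) = 0$ and
    $b^2(G_w)$ is finite~\cite{moore,matsumoto}.
  \item Both numbers are finite for a compact open subgroup
    $\prod_{w \notin S}H_w$ of $\Gbar$, and hence for each of its
    sub-products.
  \end{enumerate}
\end{fact}

To see (4), note that for almost all $w$ the group $H_w$ is an extension,
by a pro-$\ell$ group with $\ell \ne p$, of a finite simply connected group
of Lie type. When the residue field is large, the latter is perfect and has
trivial Schur multiplier~\cite{steinberg}. So $b^1(H_w) = b^2(H_w) = 0$ for
almost all $w$, and (1) and (2) apply.

\subsection{Large split places}

The rank hypothesis of Theorem~\ref{thm:csp} is used only in the next
proposition.

\begin{proposition}
  \label{prop:split}
  Assume that $r > h/2+1$, and let $\varphi \in \pi$. Then $G_v$ fixes
  $\varphi$ for all but finitely many of the places $v \notin S$ at which
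  $\bG$ splits.
\end{proposition}
\begin{proof}
  Choose a compact open subgroup $H_0 = \prod_{w \notin S}H_w$ that fixes
  $\varphi$. Let $v$ be a split place at which $H_v$ is hyperspecial, whose
  residue field $\F_q$ has $q \ge 4$ and $p \nmid q$, and such that $G_v$ does
  not fix $\varphi$. We will bound $q$. For the structure of parahoric
  subgroups see~\cite{tits}.

  Let $I \le H_v$ be an Iwahori subgroup. The maximal parahoric subgroups
  that contain $I$ correspond to the nodes of the affine Dynkin diagram, and
  any two of them generate $G_v$. Choose a node, other than that of $H_v$,
  whose removal leaves the diagram connected. Such a node exists, because a
  spanning tree has at least two leaves. Let $\cP$ be its parahoric subgroup,
  and $J \le I$ the pro-unipotent radical of $\cP$. Then $\cP$ does not fix
  $\varphi$.

  The quotient $\cP/J$ is the group of $\F_q$-points of a split almost simple
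  group of rank $l$, whose root system is contained in that of $\bG$. The
  image of $I$ is a Borel subgroup. If $\bG$ has $\nu$ positive roots, then
  \begin{align*}
    [H_v:J] = [H_v:I]\cdot[I:J] = O(q^{\nu}\cdot q^{l+\nu}) = O(q^{\dim\bG}).
  \end{align*}
  Let $H = J \times \prod_{w \ne v}H_w$. By Fact~\ref{fact:b2},
  $b^2(H) \le b^2(H_0) < \infty$. Apply Lemma~\ref{lem:fixed}, and then
  Fact~\ref{fact:mixing} and Theorem~\ref{thm:cofinite} to the lattice
  $\Gamma_{H_0}$. We obtain
  \begin{align}
    \label{eq:upper}
    \dim\pi^H = O\big(q^{\,l(h+1)/(2r-1)}\big),
  \end{align}
  with a constant that does not depend on $v$.

  On the other hand, $\cP/J$ acts on $\pi^H$. It is generated by $I/J$, which
  fixes $\varphi$, and by the subgroup $L$ that its root groups generate. So
  $L$ acts non-trivially on $\pi^H$. The group $L$ is perfect, so it acts
  non-trivially on some composition factor, and modulo its center it is a
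  simple Chevalley group of rank $l$ over $\F_q$. By the theorem of Landazuri
  and Seitz~\cite{ls}, a non-trivial projective representation of such a
  group, in characteristic prime to $q$, has degree at least $\kappa_l q^l$
  for some $\kappa_l > 0$. Thus $\dim\pi^H \ge \kappa_l q^l$. Since
  $h+1 < 2r-1$, this and \eqref{eq:upper} bound $q$.
\end{proof}

\subsection{All isotropic places}

A place that acts trivially can be added to $S$. This raises the rank, and
so improves the exponent in Theorem~\ref{thm:cofinite} as much as we like.

\begin{proposition}
  \label{prop:all}
  Let $\varphi \in \pi$ be fixed by $G_w$ for infinitely many split places
  $w \notin S$. Then $\varphi$ is fixed by $G_v$ for every $v \notin S$ at
  which $\bG$ is isotropic.
\end{proposition}
\begin{proof}
  Let $\ell$ be the residue characteristic of $v$, and let $d$ be the
  dimension of $G_v$ over $\Q_\ell$. Choose an open uniform pro-$\ell$ subgroup
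  $J_0 \le G_v$. The sets $J_n = \{g^{\ell^n} : g \in J_0\}$ are uniform open
  normal subgroups of $J_0$, of index $\ell^{nd}$, and they form a basis of
  identity neighborhoods~\cite{ddms}.

  Let $H_0 = \prod_{w \notin S}H_w$ be a compact open subgroup that fixes
  $\varphi$. Choose a set $\Sigma$ of $d$ split places outside $S \cup \{v\}$
  whose groups fix $\varphi$, and let
  \begin{align*}
    H' = \prod_{w \in \Sigma}G_w \times
    \prod_{w \notin S \cup \Sigma \cup \{v\}}H_w .
  \end{align*}
  Then $\sigma = \pi^{H'}$ is a $G_v$-module that contains $\varphi$. The
  groups $\Gamma_{H' \times J_n}$ are congruence subgroups with respect to
  $S \cup \Sigma$, and so they are lattices in a semi-simple group of rank
  $r' \ge r+d$. By Fact~\ref{fact:b2}, $b^2(H' \times J_n)$ is bounded in $n$.
  So Lemma~\ref{lem:fixed} and Theorem~\ref{thm:cofinite} give
  \begin{align}
    \label{eq:upper2}
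    \dim\sigma^{J_n} = O\big(\ell^{\,nd/(2r'-1)}\big) = o(\ell^n).
  \end{align}

  Suppose that $\sigma^{J_n} \ne \sigma^{J_{n-1}}$. Then for some $g \in J_0$
  the power $g^{\ell^{n-1}}$ acts non-trivially on $\sigma^{J_n}$, and so $g$
  acts on this space with order $\ell^n$. If $\ell = p$, then $g-1$ is
  nilpotent there and $(g-1)^{p^{n-1}} \ne 0$, so the dimension exceeds
  $\ell^{n-1}$. If $\ell \ne p$, then $g$ has an eigenvalue of order $\ell^n$.
  Its degree over $\F_p$ is the order of $p$ modulo $\ell^n$, which is at least
  a constant multiple of $\ell^n$. Either way, \eqref{eq:upper2} bounds $n$.

  Every vector of $\sigma$ is fixed by some $J_n$, so a single $J_n$ fixes all
  of $\sigma$. The kernel of the action of $G_v$ on $\sigma$ is then an open
  normal subgroup, and by Fact~\ref{fact:roots}(5) it is all of $G_v$.
\end{proof}

\section{Proofs of main theorems and corollaries}

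\begin{proof}[Proof of Theorem~\ref{thm:homology}]
  Combine Fact~\ref{fact:mixing} with Theorem~\ref{thm:cofinite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
  Write $\Gbar = G_{\is} \times G_{\an}$, where $G_{\is}$ is the restricted
  product over the places outside $S$ at which $\bG$ is isotropic. The group
  $G_{\is}$ is topologically generated by its factors, and so it is
  topologically perfect.

  By the Chebotarev theorem, $\bG$ splits at infinitely many places. So
  Propositions~\ref{prop:split} and~\ref{prop:all} show that $G_{\is}$ fixes
  every element of prime order in $\Pi$. Suppose that $\varphi \in \Pi$ and
  that $G_{\is}$ fixes $p\varphi$. Then $g \mapsto g\varphi - \varphi$ takes
  values in $\pi$, and is therefore a continuous homomorphism from $G_{\is}$ to
  an abelian group. It must be trivial. As $\Pi$ is a torsion group, induction
  on the order shows that $G_{\is}$ acts trivially on $\Pi$, and hence on
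  $Z = C^{\ab}$.

  Let $E = \Ghat/\overline{[C,C]}$, which is an extension of $\Gbar$ by $Z$.
  Let $E_{\is}$ be the preimage of $G_{\is}$, so that $Z$ is central in
  $E_{\is}$. Let $E_0 = \overline{[E_{\is},E_{\is}]}$, a normal subgroup of $E$.
  Because $Z$ is compact, $E_0$ maps onto $G_{\is}$. Hence $E_{\is} = E_0Z$, and
  $E_0$ is topologically perfect.

  The quotient $E/E_0$ is a profinite group that maps onto $G_{\an}$, with
  kernel the image of $Z$, and $\bG(k)$ has dense image in it. By the
  Margulis-Platonov property, each open normal subgroup of $E/E_0$ has the
  same preimage in $\bG(k)$ as some open subgroup of $G_{\an}$. By density it
  is the preimage of that subgroup, and so it contains the image of $Z$.
  Therefore $Z \le E_0$.

  If $g \in E$ lies above $G_{\an}$, then $x \mapsto [g,x]$ maps $E_0$ into
  $Z$. It is a continuous homomorphism, since $Z$ is central in $E_0$, and so
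  it is trivial. Thus $g$ centralizes $Z$, and $Z$ is central in $E$.

  Each $\varphi \in \Pi$ now pushes $E$ out to a central extension of $\Gbar$
  by $\R/\Z$, which splits over $\bG(k)$. This defines a homomorphism
  $\Pi \to M(S,\bG)$. An element of its kernel extends to a character of $E$,
  and such a character vanishes on $E_0 \ge Z$. So $\Pi$ embeds in the finite
  group $M(S,\bG)$.
\end{proof}

Note that the Margulis-Platonov property was not used in showing that
$G_{\is}$ acts trivially on $C^{\ab}$.

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
  The identity component of the isometry group of the universal cover is
  $G/Z(G)$, where $G$ is a semi-simple group with one factor and rank $r$. It
  has property (T). Let $\Gamma_0$ be the intersection of $\pi_1(N)$ with
  $G/Z(G)$, and let $\Gamma < G$ be its preimage. Let
  $\Lambda_0 = \pi_1(N') \cap \Gamma_0$, with preimage $\Lambda \le \Gamma$.
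  Then $[\Gamma:\Lambda] \le d$. The image of $\Lambda^{\ab}$ in $H_1(N';\Z)$
  has index at most $[\pi_1(N):\Gamma_0]$. Apply
  Theorem~\ref{thm:homology}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eisenstein}]
  The profinite completion of $\Gamma_H$ is the preimage $\widehat H$ of $H$ in
  $\Ghat$. Since $\Gamma_H^{\ab}$ is finite, it is the abelianization of
  $\widehat H$. So the sequence
  $C^{\ab} \to \Gamma_H^{\ab} \to H/\overline{[H,H]} \to 0$ is exact, and
  Theorem~\ref{thm:csp} bounds its first term.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solvable}]
  Here $h = n$, and a split place in $S$ contributes $n-1$ to $r$. The
  Margulis-Platonov property holds by~\cite{segev,segev-seitz}. For
  $\bG = \SL_{1,D}$, Prasad and Rapinchuk~\cite{pr-meta} show that $M(S,\bG)$
  is trivial if $S$ contains a finite place at which $\bG$ is isotropic, or a
  real place $v$ at which $G_v$ is not topologically simply connected. Our
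  split place is of one of these two kinds. So $C^{\ab}$ is trivial by
  Theorem~\ref{thm:csp}.

  A homomorphism from $\Gamma_H$ to a finite solvable group extends to
  $\widehat H$. The image of $C$ is both perfect and solvable, and hence
  trivial. So the homomorphism factors continuously through $H$, and its
  kernel is a congruence subgroup.
\end{proof}

\end{document}
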